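\documentclass[12pt]{article}

\usepackage{amsthm,amssymb,amsmath}
\usepackage{times}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ptwo}{\mathcal P_2}
\newcommand{\W}{\mathcal W_2}
\newcommand{\D}{\mathrm D}
\newcommand{\I}{\mathrm I}
\newcommand{\CC}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\Cp}{\mathrm{C_p}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\dT}{\delta_{\mathrm{Tal}}}
\newcommand{\dL}{\delta_{\mathrm{LS}}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\title{Sharp dimension-free stability of Talagrand's Gaussian transport-entropy inequality via irreducible decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
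\maketitle

\begin{abstract}
We find the optimal constant in Mikulincer's stability estimate for Talagrand's Gaussian transport-entropy inequality, for every value of the Poincar\'e constant. We then remove the Poincar\'e assumption: for every measure with finite second moment, the deficit is at least the relative entropy to some mixture of standard Gaussians. The constant $1$ in this bound is optimal, and a sharp analogue holds for the log-Sobolev inequality. Earlier bounds of this kind deteriorated with the dimension. Finally, at the price of a universal constant, the mixture can be taken discrete, with Shannon entropy controlled by the deficit. This answers a question of Eldan, Lehec and Shenfeld and determines both deficits up to universal factors. The proofs split a measure for as long as the average deficit decreases, and show that the remaining pieces are concentrated.
\end{abstract}

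\section{Introduction}

Let $\gamma$ be the standard Gaussian measure on $\RR^d$, with density $\varphi$, and let $\Ptwo$ be the set of probability measures on $\RR^d$ with finite second moment. Talagrand's inequality \cite{Tal} and Gross' log-Sobolev inequality \cite{Gross} say that, for $\mu\in\Ptwo$,
\begin{equation}\label{eq:basic}
\W^2(\mu,\gamma)\le 2\D(\mu\|\gamma)\le \I(\mu\|\gamma).
\end{equation}
Here $\W$ is the quadratic Wasserstein distance, and
$$\D(\mu\|\eta)=\int\ln\frac{d\mu}{d\eta}\,d\mu,\qquad \I(\mu\|\eta)=\int\norm{\nabla\ln\frac{d\mu}{d\eta}}^2d\mu$$
are the relative entropy and the relative Fisher information. The corresponding deficits are
$$\dT(\mu):=2\D(\mu\|\gamma)-\W^2(\mu,\gamma),\qquad \dL(\mu):=\I(\mu\|\gamma)-2\D(\mu\|\gamma),$$
with $\dL(\mu)=\infty$ when $\I(\mu\|\gamma)=\infty$. Both are invariant under translations, and both vanish exactly on the translates $\gamma_a$, $a\in\RR^d$, of $\gamma$. The stability problem asks what can be said about $\mu$ when a deficit is small. The deficits add up under tensor products, so one would like an answer which does not involve $d$.

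Lower bounds on $\dT$ in terms of $L_1$ transport distances were given in \cite{FIL,Cordero}. For relative entropy, Mikulincer \cite[Theorem 1]{Mik} proved that a centered measure with Poincar\'e constant $C$ satisfies
\begin{equation}\label{eq:mik1}
\dT(\mu)\ge\min\left(\frac14,\frac{(C+1)(2-2C+(C+1)\ln C)}{(C-1)^3}\right)\D(\mu\|\gamma).
\end{equation}
Some assumption is needed here, since a mixture of Gaussians can have a small deficit and still be far from every $\gamma_a$ \cite{ELS,Mik}. For this reason Eldan, Lehec and Shenfeld \cite{ELS} proposed to measure the distance to the set of all mixtures $\nu*\gamma$. They showed that $\dL(\mu)\ge c\,\W^3(\mu,\nu*\gamma)/\sqrt d$ for some $\nu$. This was strengthened in \cite[Theorem 5 and Corollary 6]{Mik}: if $\delta$ is either deficit, then for some $\nu$,
\begin{equation}\label{eq:mik2}
\delta(\mu)\ge\min\left(\frac{\D(\mu\|\nu*\gamma)^{3/2}}{3\sqrt{3d}},\frac{\D(\mu\|\nu*\gamma)}{6}\right).
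\end{equation}
Both papers ask whether the dimension can be removed. The goal of this work is to obtain the optimal forms of \eqref{eq:mik1} and \eqref{eq:mik2}.

Later work has gone in other directions. Deficit estimates under convexity assumptions on the density appear in \cite{BNT,AR}. The results of \cite{KP,MR} are $L_1$ estimates with dimension-dependent constants. In \cite{DEFFL}, $\dL$ is bounded below, uniformly in $d$, by the squared $L_2$ distance between square roots of densities. That distance is bounded, and it controls neither $\W$ nor the entropy. As far as we know, \eqref{eq:mik1} and \eqref{eq:mik2} have not been improved.

\subsection*{Results}

The Poincar\'e constant $\Cp(\mu)$ is the least $C$ such that $\mathrm{Var}_\mu(g)\le C\int\norm{\nabla g}^2d\mu$ for all smooth $g$. We write $\N_\sigma$ for the centered Gaussian with covariance $\sigma^2\mathrm I_d$. Our first result is the sharp version of \eqref{eq:mik1}.

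\begin{theorem}\label{thm:poincare}
Let $\mu$ be a centered measure on $\RR^d$ with $\Cp(\mu)\le\sigma^2$, where $\sigma>0$. Then
$$\dT(\mu)\ge\frac{4(\sigma-1-\ln\sigma)}{\sigma^2-1-2\ln\sigma}\,\D(\mu\|\gamma),$$
where the fraction equals $1$ at $\sigma=1$. Equality holds for $\mu=\N_\sigma$.
\end{theorem}

For large $C=\sigma^2$ the constant behaves like $4/\sqrt C$, while the one in \eqref{eq:mik1} behaves like $\ln(C)/C$. At $\sigma=1$, the Poincar\'e inequality may be replaced by a condition on linear functions alone. We say that $\mu$ is \emph{$\sigma$-sub-Gaussian} if
$$\int e^{\langle h,x\rangle}d\mu(x)\le e^{\sigma^2\norm h^2/2}\quad\text{for all }h\in\RR^d.$$
Such a measure is centered, and $\Cov(\mu)\preceq\sigma^2\mathrm I_d$.

\begin{theorem}\label{thm:subg}
If $\mu$ is $1$-sub-Gaussian, then $\dT(\mu)\ge\D(\mu\|\gamma)$. Equivalently,
$$\W^2(\mu,\gamma)\le\D(\mu\|\gamma).$$
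\end{theorem}

This gain of a factor $2$ in Talagrand's inequality was obtained by Aishwarya and Rotem \cite{AR}, with a dimensional refinement, for even strongly log-concave measures. Theorem \ref{thm:subg} needs neither symmetry nor convexity. It is the key step towards our main result, which makes no assumption on the measure.

\begin{theorem}\label{thm:mixture}
For every $\mu\in\Ptwo$ there are measures $\nu,\nu'$, with the same mean as $\mu$ and with $\Cov(\nu),\Cov(\nu')\preceq\Cov(\mu)$, such that
$$\dT(\mu)\ge\D(\mu\|\nu*\gamma)\qquad\text{and}\qquad\dL(\mu)\ge2\D(\mu\|\nu'*\gamma).$$
In every dimension, the constants $1$ and $2$ cannot be increased, even if $\nu,\nu'$ are allowed to be arbitrary.
\end{theorem}

Not every mixture has a small deficit, so it remains to ask which mixtures can occur. Consider a countable decomposition $\mu=\sum_kp_k\mu_k$ into probability measures. Let $m_k$ be the mean of $\mu_k$, let $p$ be the discrete measure which puts weight $p_k$ at $m_k$, and set
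$$S=-\sum_kp_k\ln p_k,\qquad\bar\D=\sum_kp_k\D(\mu_k\|\gamma_{m_k}),\qquad\bar\I=\sum_kp_k\I(\mu_k\|\gamma_{m_k}).$$
For $\eta\in\Ptwo$, let $\CC(\eta)=\sup\EE\langle Y,G\rangle$, the supremum being over couplings of $Y\sim\eta$ and $G\sim\gamma$. The next theorem evaluates both deficits up to universal factors, which we have not tried to optimize.

\begin{theorem}\label{thm:discrete}
Let $\mu\in\Ptwo$.
\begin{enumerate}
\item[(i)] Every countable decomposition satisfies $\dL(\mu)\le2S+\bar\I$. If $\dL(\mu)<\infty$, there is one for which
$$\dL(\mu)\ge S+\frac{\bar\I}{50}.$$
\item[(ii)] Every countable decomposition satisfies $\dT(\mu)\le2\CC(p)+2\bar\D$. If $\dT(\mu)<\infty$, there is one for which
$$\dT(\mu)\ge\max\left(\frac S3,\frac{\bar\D}{200},\frac{\CC(p)}{200}\right).$$
\end{enumerate}
\end{theorem}

The question posed in \cite{ELS} is whether there is always a discrete $p$ such that its Shannon entropy and $\W^2(\mu,p*\gamma)$ are both at most a universal multiple of $\dL(\mu)$. The authors also ask about replacing $\W^2$ by relative entropy or by Fisher information. The answer is positive in all three cases.

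\begin{corollary}\label{cor:els}
If $\dL(\mu)<\infty$, there are discrete measures $p$ and $w$, each of Shannon entropy at most $\dL(\mu)$, such that
$$\W^2(\mu,p*\gamma)\le50\,\dL(\mu),\qquad\D(\mu\|p*\gamma)\le25\,\dL(\mu),\qquad\I(\mu\|w*\gamma)\le600\,\dL(\mu).$$
\end{corollary}

Lastly, Theorem \ref{thm:subg} extends to all $\sigma$, with the optimal order of decay as $\sigma\to\infty$.

\begin{corollary}\label{cor:subg}
There is a universal $c>0$ such that every $\sigma$-sub-Gaussian measure satisfies $\dT(\mu)\ge\frac{c}{1+\sigma}\D(\mu\|\gamma)$.
\end{corollary}

\subsection*{Organization}
Section \ref{sec:optimal} shows that the constants in Theorems \ref{thm:poincare}--\ref{thm:mixture} are optimal. Section \ref{sec:method} develops the tools, which are used in Section \ref{sec:stability} to prove the four theorems. The two corollaries are derived in Section \ref{sec:applications}.

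\section{Optimality of the constants}\label{sec:optimal}

For the Gaussian $\N_\sigma$ we have $\Cp(\N_\sigma)=\sigma^2$, $\W^2(\N_\sigma,\gamma)=d(\sigma-1)^2$ and
\begin{gather*}
2\D(\N_\sigma\|\gamma)=d(\sigma^2-1-2\ln\sigma),\\
\dT(\N_\sigma)=2d(\sigma-1-\ln\sigma),\qquad\dL(\N_\sigma)=d(\sigma^{-2}-1+2\ln\sigma).
\end{gather*}
This gives the equality case of Theorem \ref{thm:poincare}, and the optimality of the order $1/\sigma$ in Corollary \ref{cor:subg}.

Now let $\mu$ be $1$-sub-Gaussian and let $\nu$ be any probability measure. The density of $\nu*\gamma$ with respect to $\gamma$ is $u(x)=\int e^{\langle y,x\rangle-\norm y^2/2}d\nu(y)$, so $\int u\,d\mu\le1$. By Jensen's inequality,
$$\D(\mu\|\nu*\gamma)=\D(\mu\|\gamma)-\int\ln u\,d\mu\ge\D(\mu\|\gamma).$$
This applies to $\mu=\N_\sigma$ for $\sigma<1$. As $\sigma\uparrow1$, the ratios of $\dT(\N_\sigma)$ and $\dL(\N_\sigma)$ to $\D(\N_\sigma\|\gamma)$ tend to $1$ and $2$. Hence the constants in Theorems \ref{thm:subg} and \ref{thm:mixture} are optimal.

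\section{The F\"ollmer drift and irreducible decompositions}\label{sec:method}

The arguments of \cite{ELS,Mik} decompose $\mu$ by stopping the F\"ollmer process at a fixed time. This shrinks the measure in all directions at once, and repairing the variance costs a factor depending on $d$. We choose instead the decomposition which minimizes the average deficit, and we use the F\"ollmer drift only through its energy. The idea that a measure which is not concentrated can be split so as to decrease an information functional is due to Austin \cite{Aus1,Aus2}, who applied it to the dual total correlation on product spaces. Envelopes of entropic functionals over all decompositions are also a familiar tool in information theory, see \cite{GN}.

Throughout, $\Ptwo$ carries the metric $\W$. For $\rho\in\Ptwo$, let $m(\rho)$ be its mean, $\bar\rho$ its centered translate and $M(\rho)=\int\norm x^2d\rho$. We will often use the identities
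\begin{gather}
\W^2(\rho,\gamma)=M(\rho)+d-2\CC(\rho),\label{eq:WC}\\
\D(\rho\|\gamma_{m(\rho)})=\D(\bar\rho\|\gamma)=\D(\rho\|\gamma)-\tfrac12\norm{m(\rho)}^2,\nonumber\\
\I(\rho\|\gamma_{m(\rho)})=\I(\bar\rho\|\gamma)=\I(\rho\|\gamma)-\norm{m(\rho)}^2.\nonumber
\end{gather}

\subsection{The energy of the F\"ollmer drift}

This subsection collects known facts. Suppose that $\D(\mu\|\gamma)<\infty$, and let $X\sim\mu$ and $G\sim\gamma$ be independent. Let $\mu^{(t)}$ be the law of $\sqrt tX+\sqrt{1-t}\,G$, which is the Ornstein--Uhlenbeck evolution of $\mu$ at time $\frac12\ln\frac1t$, and set
$$e(t)=\frac1t\,\I(\mu^{(t)}\|\gamma),\qquad0<t<1.$$
In the notation of \cite{Mik}, $e(t)=\EE\norm{v_t}^2$, where $v_t$ is the F\"ollmer drift. The function $e$ is finite and non-decreasing, and
\begin{equation}\label{eq:flow}
2\D(\mu^{(t)}\|\gamma)=\int_0^te(u)\,du\quad(0<t\le1),\qquad\W(\mu,\gamma)\le\int_0^1\frac{\sqrt{e(t)}}{2\sqrt t}\,dt.
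\end{equation}
The first formula is de Bruijn's identity (see \cite{BGL}). The second is the bound of Otto and Villani \cite{OV}, according to which the $\W$-speed of the Ornstein--Uhlenbeck flow is at most $\sqrt{\I}$.

Suppose further that $\mu$ is centered and $\Cp(\mu)\le C$. Then $\Cp(\mu^{(t)})\le1+(C-1)t$, and applying the Poincar\'e inequality to the drift gives $e(t)\le t(1+(C-1)t)e'(t)$; see the proof of \cite[Theorem 1]{FIL}, or \cite[Section 3.2]{Mik}. In other words,
\begin{equation}\label{eq:monotone}
t\mapsto\frac{1+(C-1)t}{t}\,e(t)\quad\text{is non-decreasing.}
\end{equation}
Under the same assumptions, \cite[Theorem 1]{FIL} states that
\begin{equation}\label{eq:FIL}
\dL(\mu)\ge\frac{C\ln C-C+1}{(C-1)^2}\,\I(\mu\|\gamma).
\end{equation}
The constant is $\frac12$ for $C=1$, and it exceeds $\frac1{50}$ for $C=171$.

\subsection{Irreducible decompositions}

A \emph{decomposition} of $\mu$ is a Borel probability measure $\Pi$ on $\Ptwo$ with $\int\rho\,d\Pi(\rho)=\mu$. For any reference measure $\eta$, the chain rule gives
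\begin{equation}\label{eq:chain}
\int\D(\rho\|\eta)\,d\Pi(\rho)=\D(\mu\|\eta)+\int\D(\rho\|\mu)\,d\Pi(\rho).
\end{equation}
For a countable decomposition the last term is at most $S$, because $\mu_k\le\mu/p_k$.

Let $\delta$ be one of the two deficits. We call $\rho$ \emph{$\delta$-irreducible} if $\delta(\rho)<\infty$ and
$$\delta(\rho)\le q\,\delta(\rho_1)+(1-q)\,\delta(\rho_2)\quad\text{whenever }\rho=q\rho_1+(1-q)\rho_2,\ 0<q<1.$$

\begin{lemma}\label{lem:lsc}
Both deficits are lower semicontinuous on $\Ptwo$.
\end{lemma}
\begin{proof}
For $\dT$ this follows from the lower semicontinuity of relative entropy. For $\dL$, let $\rho_n\to\rho$ with $\dL(\rho_n)$ bounded. The HWI inequality \cite{OV,Vil} gives, for all $\eta\in\Ptwo$,
$$\D(\rho_n\|\gamma)\le\D(\eta\|\gamma)+\W(\rho_n,\eta)\sqrt{\I(\rho_n\|\gamma)}.$$
The choice $\eta=\gamma$ shows that $\I(\rho_n\|\gamma)$ is bounded. Therefore $\I(\rho\|\gamma)\le\liminf\I(\rho_n\|\gamma)<\infty$, by lower semicontinuity of the Fisher information. The choice $\eta=\rho$ then gives $\limsup\D(\rho_n\|\gamma)\le\D(\rho\|\gamma)<\infty$.
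\end{proof}

\begin{lemma}\label{lem:decomp}
If $\delta(\mu)<\infty$, then $\mu$ has a decomposition $\Pi$ such that $\int\delta\,d\Pi\le\delta(\mu)$ and $\Pi$-almost every $\rho$ is $\delta$-irreducible.
\end{lemma}
\begin{proof}
Choose a continuous $\chi\ge0$ with $\chi(x)/\norm x^2\to\infty$ at infinity and $\int\chi\,d\mu<\infty$. The sets $\{\rho:\int\chi\,d\rho\le R\}$ are compact in $\Ptwo$. By Markov's inequality, every decomposition of $\mu$ gives such a set mass at least $1-R^{-1}\int\chi\,d\mu$. The decompositions thus form a tight family, which is also weakly closed. By Lemma \ref{lem:lsc}, some decomposition $\Pi$ minimizes $\int\delta\,d\Pi$, and comparison with the trivial decomposition gives $\int\delta\,d\Pi\le\delta(\mu)$.

The triples $(q,\rho_1,\rho_2)$ with $q\delta(\rho_1)+(1-q)\delta(\rho_2)<\delta(q\rho_1+(1-q)\rho_2)$ form a Borel set. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, the set of measures $\rho=q\rho_1+(1-q)\rho_2$ arising from such triples is universally measurable, and on it a triple can be selected as a universally measurable function of $\rho$. If this set had positive $\Pi$-measure, splitting each of its elements according to the selection would strictly decrease $\int\delta\,d\Pi$.
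\end{proof}

\subsection{Properties of irreducible measures}

\begin{lemma}\label{lem:talirr}
If $\rho$ is $\dT$-irreducible, then $\bar\rho$ is $1$-sub-Gaussian.
\end{lemma}
\begin{proof}
By Brenier's theorem \cite{Vil}, there is a convex $\Phi:\RR^d\to\RR$ whose gradient pushes $\gamma$ to $\rho$. Since $\nabla\Phi\in L_2(\gamma)$, also $\Phi\in L_2(\gamma)$. Hence $\Psi(h):=\int\Phi\,d\gamma_h$ is smooth, with $\nabla\Psi(h)=\int\nabla\Phi\,d\gamma_h$. The Legendre transform $\Phi^*$ is in $L_1(\rho)$, and $\CC(\rho)=\int\Phi^*d\rho+\Psi(0)$. Young's inequality $\langle x+h,y\rangle\le\Phi(x+h)+\Phi^*(y)$ shows that, for all $\eta\in\Ptwo$ and $h\in\RR^d$,
\begin{equation}\label{eq:young}
\CC(\eta)\le\int\Phi^*d\eta+\Psi(h)-\langle h,m(\eta)\rangle.
\end{equation}

Let $\eta$ be a probability measure with a bounded density relative to $\rho$. For small $\varepsilon>0$, write $\rho=\varepsilon\eta+(1-\varepsilon)\eta_\varepsilon$. By irreducibility, \eqref{eq:WC} and \eqref{eq:chain},
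$$0\le\varepsilon\D(\eta\|\rho)+(1-\varepsilon)\D(\eta_\varepsilon\|\rho)+\varepsilon\CC(\eta)+(1-\varepsilon)\CC(\eta_\varepsilon)-\CC(\rho).$$
The density of $\eta_\varepsilon$ relative to $\rho$ is $1+O(\varepsilon)$ uniformly, so $\D(\eta_\varepsilon\|\rho)=O(\varepsilon^2)$. Applying \eqref{eq:young} to $\eta_\varepsilon$ with $h=0$, we get
$$(1-\varepsilon)\CC(\eta_\varepsilon)-\CC(\rho)\le-\varepsilon\left(\int\Phi^*d\eta+\Psi(0)\right).$$
Dividing by $\varepsilon$ and letting $\varepsilon\to0$ yields $\int\Phi^*d\eta+\Psi(0)\le\D(\eta\|\rho)+\CC(\eta)$. A second use of \eqref{eq:young} turns this into
$$\langle h,m(\eta)\rangle-\D(\eta\|\rho)\le\Psi(h)-\Psi(0).$$
Take $\eta$ proportional to $e^{\langle h,y\rangle}\mathbf 1_{\{\norm y\le R\}}\rho(dy)$ and let $R\to\infty$. Then
\begin{equation}\label{eq:laplace}
\Lambda(h):=\ln\int e^{\langle h,y\rangle}d\rho(y)\le\Psi(h)-\Psi(0).
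\end{equation}
In the other direction, a change of measure and Jensen's inequality give
$$\Lambda(h)=\ln\int e^{\langle h,\nabla\Phi(x)\rangle-\langle h,x\rangle+\norm h^2/2}\,d\gamma_h(x)\ge\langle h,\nabla\Psi(h)\rangle-\frac{\norm h^2}2.$$
We conclude as in Herbst's argument. Fix $h$ and put $\psi(r)=\Psi(rh)-\Psi(0)$. The last two displays show that $r\psi'(r)-\psi(r)\le r^2\norm h^2/2$, that is, $(\psi(r)/r)'\le\norm h^2/2$. Moreover $\psi(r)/r\to\psi'(0)=\langle h,m(\rho)\rangle$ as $r\to0$. So by \eqref{eq:laplace},
$$\Lambda(h)\le\psi(1)\le\langle h,m(\rho)\rangle+\frac{\norm h^2}2.\qedhere$$
\end{proof}

For the log-Sobolev deficit we use splittings of a special form. Let $H(q)=-q\ln q-(1-q)\ln(1-q)$. Suppose that $\dL(\rho)<\infty$, and let $\theta$ be a bounded Lipschitz function such that $q:=\int\sin^2\theta\,d\rho\in(0,1)$. Set
$$\rho_1=\frac{\sin^2\theta}{q}\,\rho,\qquad\rho_2=\frac{\cos^2\theta}{1-q}\,\rho.$$
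If $u=\sqrt{d\rho/d\gamma}$, then $\I(\rho\|\gamma)=4\int\norm{\nabla u}^2d\gamma$ and
$$\norm{\nabla(u\sin\theta)}^2+\norm{\nabla(u\cos\theta)}^2=\norm{\nabla u}^2+u^2\norm{\nabla\theta}^2.$$
Combining this with \eqref{eq:chain}, we obtain
\begin{equation}\label{eq:split}
q\dL(\rho_1)+(1-q)\dL(\rho_2)-\dL(\rho)=\int\left(4\norm{\nabla\theta}^2+2H(\sin^2\theta)\right)d\rho-2H(q).
\end{equation}

\begin{lemma}\label{lem:lsirr}
Suppose that $\dL(\rho)<\infty$.
\begin{enumerate}
\item[(a)] If $\rho$ is $\dL$-irreducible, then $\Cp(\rho)\le1$.
\item[(b)] If the quantity in \eqref{eq:split} is at least $-H(q)$ for every such $\theta$, then $\Cp(\rho)\le171$.
\end{enumerate}
\end{lemma}
\begin{proof}
It is enough to check the Poincar\'e inequality on bounded Lipschitz functions $g$.

For (a), take $\theta=\frac\pi4+\varepsilon g$. Then $\sin^2\theta=\frac12+\varepsilon g+O(\varepsilon^3)$, and $H(\frac12+x)=\ln2-2x^2+O(x^4)$. So the right-hand side of \eqref{eq:split} equals
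$$4\varepsilon^2\left(\int\norm{\nabla g}^2d\rho-\mathrm{Var}_\rho(g)\right)+O(\varepsilon^4),$$
and it is non-negative by assumption.

For (b), the assumption reads
\begin{equation}\label{eq:capacity}
H\left(\int\sin^2\theta\,d\rho\right)\le\int\left(4\norm{\nabla\theta}^2+2H(\sin^2\theta)\right)d\rho,
\end{equation}
and this is trivially true when $q\in\{0,1\}$ as well. We use a truncation argument in the style of Maz'ya. Suppose first that $g\ge0$ and $\rho(g>0)\le\frac12$. For $r>0$, let
$$\theta_r=\frac\pi2\min\left(1,\,2\left(\frac{g^2}r-1\right)_+\right),\qquad q_r=\int\sin^2\theta_r\,d\rho,\qquad E_r=\left\{r<g^2<\tfrac32r\right\}.$$
Then $\rho(g^2\ge\frac32r)\le q_r\le\frac12$, so $H(q_r)\ge2\ln2\cdot\rho(g^2\ge\frac32r)$ by concavity of $H$. Also, almost everywhere,
$$H(\sin^2\theta_r)\le\ln2\cdot\mathbf 1_{E_r},\qquad\norm{\nabla\theta_r}^2=\frac{4\pi^2g^2\norm{\nabla g}^2}{r^2}\mathbf 1_{E_r}.$$
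Apply \eqref{eq:capacity} to $\theta_r$ and integrate over $r\in(0,\infty)$ to get
$$\frac{4\ln2}3\int g^2d\rho\le8\pi^2\int\norm{\nabla g}^2d\rho+\frac{2\ln2}3\int g^2d\rho.$$
Thus $\int g^2d\rho\le\frac{12\pi^2}{\ln2}\int\norm{\nabla g}^2d\rho$, where $\frac{12\pi^2}{\ln2}<171$. For a general $g$ with median $a$, add the inequalities for $(g-a)_+$ and $(g-a)_-$.
\end{proof}

\section{Stability estimates}\label{sec:stability}

In Theorems \ref{thm:poincare} and \ref{thm:subg} we may assume that $\D(\mu\|\gamma)<\infty$, since otherwise $\dT(\mu)=\infty$.

\subsection{Measures satisfying a Poincar\'e inequality}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
Put $c(t)=1+(\sigma^2-1)t$ and
$$a(t)=\frac{c(t)e(t)}t,\qquad b(t)=\frac{2t}{\sqrt{c(t)}},\qquad d\omega=\frac{dt}{2\sqrt{c(t)}}\ \text{ on }(0,1).$$
The function $a$ is non-decreasing by \eqref{eq:monotone}. So is $b$, because $(t^2/c(t))'=t(1+c(t))/c(t)^2>0$. In this notation, \eqref{eq:flow} becomes
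$$2\D(\mu\|\gamma)=\int ab\,d\omega,\qquad\W(\mu,\gamma)\le\int\sqrt a\,d\omega.$$
By the Cauchy--Schwarz inequality, followed by Chebyshev's inequality for monotone functions,
$$\W^2(\mu,\gamma)\le\int d\omega\int a\,d\omega\le\frac{\left(\int d\omega\right)^2}{\int b\,d\omega}\int ab\,d\omega.$$
We have $\int d\omega=\frac1{\sigma+1}$ and $\int b\,d\omega=\frac{\sigma^2-1-2\ln\sigma}{(\sigma^2-1)^2}$, the latter being $\frac12$ when $\sigma=1$. Therefore
$$\W^2(\mu,\gamma)\le\frac{(\sigma-1)^2}{\sigma^2-1-2\ln\sigma}\cdot2\D(\mu\|\gamma),$$
which is the claim after rearranging.
\end{proof}

\subsection{Sub-Gaussian measures}

The proof rests on two observations. Dilation decreases $\D(\mu\|\gamma)-\W^2(\mu,\gamma)$, at the rate $\W^2(\mu,\gamma)$. A dilated measure may fail to be $1$-sub-Gaussian, but its centered irreducible pieces are $1$-sub-Gaussian, and passing to them costs almost nothing. A negative value of this functional could therefore be amplified indefinitely, whereas it is bounded below on the class.

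\begin{proof}[Proof of Theorem \ref{thm:subg}]
Let $\mathcal S$ be the set of $1$-sub-Gaussian measures with finite relative entropy to $\gamma$. Fix $s>1$, and for $\rho\in\Ptwo$ of finite entropy define
\begin{align*}
F(\rho)&:=\dT(\rho)-\D(\rho\|\N_s)+d\ln s\\
&\phantom{:}=\D(\rho\|\gamma)-\W^2(\rho,\gamma)+\tfrac12(1-s^{-2})M(\rho).
\end{align*}
For $\rho\in\mathcal S$ we have $M(\rho)\le d$, and so
\begin{equation}\label{eq:Flower}
F(\rho)\ge-\W^2(\rho,\gamma)\ge-2d.
\end{equation}
In particular $\alpha:=\inf_{\mathcal S}F$ is finite. Let $X\sim\mu\in\mathcal S$, and let $\eta$ be the law of $sX$.

We first claim that $\alpha\le F(\eta)$. Let $\Pi$ be the decomposition of $\eta$ given by Lemma \ref{lem:decomp} for $\dT$. By Lemma \ref{lem:talirr}, $\bar\rho\in\mathcal S$ for $\Pi$-almost every $\rho$. Since $\eta$ is $s$-sub-Gaussian, the Gibbs variational principle gives
$$\D(\rho\|\eta)\ge\sup_h\left(\langle h,m(\rho)\rangle-\frac{s^2\norm h^2}2\right)=\frac{\norm{m(\rho)}^2}{2s^2}=\D(\rho\|\N_s)-\D(\bar\rho\|\N_s).$$
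These quantities are $\Pi$-integrable, because $\dT$ and $M$ are. It follows from \eqref{eq:chain} that
$$\int\D(\bar\rho\|\N_s)\,d\Pi\ge\int\big(\D(\rho\|\N_s)-\D(\rho\|\eta)\big)\,d\Pi=\D(\eta\|\N_s).$$
We also have $\int\dT(\bar\rho)\,d\Pi\le\dT(\eta)$. Hence $\alpha\le\int F(\bar\rho)\,d\Pi\le F(\eta)$, as claimed.

Next we compare $F(\eta)$ with $F(\mu)$. We have $M(\eta)=s^2M(\mu)$, $\CC(\eta)=s\,\CC(\mu)$ and
$$\D(\eta\|\gamma)=\D(\mu\|\gamma)-d\ln s+\tfrac12(s^2-1)M(\mu).$$
Using \eqref{eq:WC} and $M(\mu)\le d$,
\begin{align*}
F(\eta)-F(\mu)&=-d\ln s+2(s-1)\CC(\mu)-\frac{s^2-1}{2s^2}M(\mu)\\
&=-(s-1)\W^2(\mu,\gamma)+d(s-1-\ln s)+\frac{(2s+1)(s-1)^2}{2s^2}M(\mu)\\
&\le-(s-1)\W^2(\mu,\gamma)+2d(s-1)^2.
\end{align*}
Together with the claim and \eqref{eq:Flower}, this shows that $\alpha\le sF(\mu)+2d(s-1)^2$. Taking the infimum over $\mu\in\mathcal S$ gives $\alpha\le s\alpha+2d(s-1)^2$, that is, $\alpha\ge-2d(s-1)$. Consequently, every $\mu\in\mathcal S$ satisfies
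$$\D(\mu\|\gamma)-\W^2(\mu,\gamma)\ge-2d(s-1)-\tfrac d2(1-s^{-2}).$$
It remains to let $s\downarrow1$.
\end{proof}

\subsection{Arbitrary measures and Gaussian mixtures}

\begin{proof}[Proof of Theorem \ref{thm:mixture}]
If the deficit in question is infinite, the point mass at $m(\mu)$ will do. Otherwise, let $\Pi$ be given by Lemma \ref{lem:decomp} for $\dT$, and let $\nu$ be the law of $m(\rho)$ under $\Pi$. Then $m(\nu)=m(\mu)$ and $\Cov(\mu)=\Cov(\nu)+\int\Cov(\rho)\,d\Pi\succeq\Cov(\nu)$. By Lemma \ref{lem:talirr} and Theorem \ref{thm:subg}, almost every $\rho$ satisfies
$$\dT(\rho)=\dT(\bar\rho)\ge\D(\bar\rho\|\gamma)=\D(\rho\|\gamma_{m(\rho)}).$$
Since $\int\gamma_{m(\rho)}\,d\Pi=\nu*\gamma$, the joint convexity of relative entropy gives
$$\dT(\mu)\ge\int\dT(\rho)\,d\Pi\ge\int\D(\rho\|\gamma_{m(\rho)})\,d\Pi\ge\D(\mu\|\nu*\gamma).$$

For the second inequality, apply Lemma \ref{lem:decomp} to $\dL$. By Lemma \ref{lem:lsirr}(a) and \eqref{eq:FIL}, almost every piece satisfies $\dL(\bar\rho)\ge\frac12\I(\bar\rho\|\gamma)$. This is equivalent to $\dL(\bar\rho)\ge2\D(\bar\rho\|\gamma)$, and we conclude in the same way. Optimality was shown in Section \ref{sec:optimal}.
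\end{proof}

\subsection{Discrete mixtures}

To obtain countably many pieces, we charge for the entropy of the weights. Given a countable decomposition of $\mu$, we let $(K,X)$ be a random pair with $\PP(K=k)=p_k$ and with $X\sim\mu_k$ conditionally on $K=k$.

\begin{lemma}\label{lem:discrete}
If $\dL(\mu)<\infty$, then $\mu$ has a countable decomposition such that, with $v=\nabla\ln\frac{d\mu}{d\gamma}$,
$$S+\frac{\bar\I}{50}\le\dL(\mu)\qquad\text{and}\qquad\EE\norm{v(X)-m_K}^2\le2\bar\I+2S.$$
\end{lemma}
\begin{proof}
We minimize $S+\sum_kp_k\dL(\mu_k)$ over countable decompositions. To see that a minimizer exists, take a minimizing sequence $(p_k^n,\mu_k^n)_k$ with $p_1^n\ge p_2^n\ge\cdots$. Since $p_k^n\le1/k$, the tail $\sum_{k>N}p_k^n$ is at most $1/\ln N$ times the entropy of the weights, which is bounded in $n$. So, along a subsequence, $p_k^n\to p_k$ for all $k$, and $\sum_kp_k=1$. If $p_k>0$, the bound $\mu_k^n\le\mu/p_k^n$ makes $(\mu_k^n)_n$ relatively compact in $\Ptwo$, and we may assume that $\mu_k^n\to\mu_k$. Then $\sum_kp_k\mu_k\le\mu$, with equality because both sides have mass one. By Lemma \ref{lem:lsc} and Fatou's lemma, the limit is a minimizer. Comparison with the trivial decomposition gives
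\begin{equation}\label{eq:minimal}
S+\sum_kp_k\dL(\mu_k)\le\dL(\mu).
\end{equation}

Splitting $\mu_k$ into two pieces with weights $q$ and $1-q$ increases $S$ by $p_kH(q)$. By minimality, each $\mu_k$ therefore satisfies the assumption of Lemma \ref{lem:lsirr}(b). Now \eqref{eq:FIL} gives $\dL(\mu_k)\ge\frac1{50}\I(\mu_k\|\gamma_{m_k})$, and the first assertion follows from \eqref{eq:minimal}.

Let $v_k=\nabla\ln\frac{d\mu_k}{d\gamma}$, so that $\EE\norm{v_K(X)-m_K}^2=\bar\I$. Since $\sum_kp_k\I(\mu_k\|\gamma)=\bar\I+\EE\norm{m_K}^2$ is finite, the series of densities can be differentiated term by term in $L_1(\gamma)$. This gives $v(X)=\EE[v_K(X)|X]$. Hence, by \eqref{eq:chain} and \eqref{eq:minimal},
\begin{align*}
\EE\norm{v_K(X)-v(X)}^2&=\sum_kp_k\I(\mu_k\|\gamma)-\I(\mu\|\gamma)\\
&=\sum_kp_k\dL(\mu_k)-\dL(\mu)+2\sum_kp_k\D(\mu_k\|\mu)\le-S+2S=S.
\end{align*}
The second assertion follows from the triangle inequality.
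\end{proof}

The next lemma compares $\dT(\mu)$ with the quantities attached to an arbitrary decomposition.

\begin{lemma}\label{lem:twosided}
Every countable decomposition satisfies $\dT(\mu)\le2\CC(p)+2\bar\D$. If $S$ and $\bar\D$ are finite, then also $\dT(\mu)\ge2\CC(p)-2\bar\D-6S$.
\end{lemma}
\begin{proof}
We may assume that $\bar\D<\infty$. By \eqref{eq:chain},
\begin{equation}\label{eq:Dbounds}
2\bar\D+\EE\norm{m_K}^2-2S\le2\D(\mu\|\gamma)\le2\bar\D+\EE\norm{m_K}^2.
\end{equation}
Put $Y=X-m_K$, so that $\EE[Y|K]=0$. For any coupling of $(K,X)$ with $G\sim\gamma$,
\begin{equation}\label{eq:expand}
\EE\norm{X-G}^2=\EE\norm{m_K}^2-2\EE\langle m_K,G\rangle+\EE\norm{Y-G}^2.
\end{equation}
Taking $(X,G)$ to be optimal gives $\W^2(\mu,\gamma)\ge\EE\norm{m_K}^2-2\CC(p)$, and the first bound follows from \eqref{eq:Dbounds}.

For the second bound, couple $K$ and $G$ so that $\EE\langle m_K,G\rangle=\CC(p)$, and let $\eta_k$ be the law of $G$ given $K=k$. Then $\gamma=\sum_kp_k\eta_k$, so $\sum_kp_k\D(\eta_k\|\gamma)\le S$. Given $K=k$, couple $Y\sim\bar\mu_k$ with $G\sim\eta_k$ optimally. By Talagrand's inequality,
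$$\EE\norm{Y-G}^2\le2\sum_kp_k\left(\W^2(\bar\mu_k,\gamma)+\W^2(\eta_k,\gamma)\right)\le4\bar\D+4S.$$
So \eqref{eq:expand} gives $\W^2(\mu,\gamma)\le\EE\norm{m_K}^2-2\CC(p)+4\bar\D+4S$, and we use \eqref{eq:Dbounds} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
The lower bound in (i) is part of Lemma \ref{lem:discrete}. For the upper bound, which is essentially \cite[Proposition 5]{ELS}, assume that $S$ and $\bar\I$ are finite. Convexity gives $\I(\mu\|\gamma)\le\bar\I+\EE\norm{m_K}^2$, and we subtract the first inequality of \eqref{eq:Dbounds}.

The upper bound in (ii) is in Lemma \ref{lem:twosided}. For the lower bound we decompose a smoothed version of $\mu$. Let $X\sim\mu$ and $G\sim\gamma$ be independent, and let $Z=(X+G)/\sqrt2$, whose law is $\mu':=\mu^{(1/2)}$. Put $v=\nabla\ln\frac{d\mu'}{d\gamma}$, let $\lambda_z$ be the law of $X$ given $Z=z$, and write $\beta_c$ for the Gaussian with mean $c$ and covariance $\frac12\mathrm I_d$. Differentiating the density of $Z$ shows that $m(\lambda_z)=(z+v(z))/\sqrt2$. Define
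$$A=\EE\,\D(\lambda_Z\|\beta_{m(\lambda_Z)}).$$

For $b\in\RR^d$, let $Q_b$ be the law that $(X,Z)$ would have if $\mu$ were $\gamma_{\sqrt2b}$. Under $Q_b$ we have $Z\sim\gamma_b$, and $X$ given $Z=z$ has law $\beta_{(z+b)/\sqrt2}$. Moreover,
\begin{equation}\label{eq:conditional}
\D(\lambda_z\|\beta_{(z+b)/\sqrt2})=\D(\lambda_z\|\beta_{m(\lambda_z)})+\tfrac12\norm{v(z)-b}^2.
\end{equation}
The relative entropy of $(X,Z)$ with respect to $Q_0$ equals $\D(\mu\|\gamma)$. Computing it by conditioning on $Z$, we find
$$\D(\mu\|\gamma)=\D(\mu'\|\gamma)+A+\tfrac12\I(\mu'\|\gamma).$$
Let $de$ be the Stieltjes measure of $e$ on $(0,1)$. By \eqref{eq:flow}, and since $\I(\mu'\|\gamma)=\frac12e(\frac12)$,
$$\dL(\mu')+2A=\int_0^1\left|e(t)-e(\tfrac12)\right|dt=\int\min(t,1-t)\,de(t).$$
On the other hand, \eqref{eq:flow} and Cauchy--Schwarz give $\W^2(\mu,\gamma)\le\int_0^1\frac{e(t)}{2\sqrt t}dt$, so that
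$$\dT(\mu)\ge\int_0^1\left(1-\frac1{2\sqrt t}\right)e(t)\,dt=\int(\sqrt t-t)\,de(t).$$
By concavity, $\sqrt t-t\ge(\sqrt2-1)\min(t,1-t)$. We have thus shown that
\begin{equation}\label{eq:transfer}
\dL(\mu')+2A\le\tfrac52\,\dT(\mu).
\end{equation}

Let $\mu'=\sum_kp_k\mu'_k$ be given by Lemma \ref{lem:discrete}, with means $b_k$, entropy $S$ and average Fisher information $\bar\I'$. Realize its label $K$ so that $K$ and $X$ are conditionally independent given $Z$, and let $\mu_k$ be the law of $X$ given $K=k$. Then $\mu=\sum_kp_k\mu_k$, with the same $S$. The entropy $\D(\mu_k\|\gamma_{m_k})$ is at most $\D(\mu_k\|\gamma_{\sqrt2b_k})$. That, in turn, is at most the relative entropy of the law of $(X,Z)$ given $K=k$, with respect to $Q_{b_k}$. Conditioning on $Z$ and using \eqref{eq:conditional}, the log-Sobolev inequality and Lemma \ref{lem:discrete}, we get
\begin{align*}
\bar\D&\le\sum_kp_k\D(\mu'_k\|\gamma_{b_k})+A+\tfrac12\EE\norm{v(Z)-b_K}^2\\
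&\le\tfrac32\bar\I'+S+A\le75\,\dL(\mu')+A.
\end{align*}
By \eqref{eq:transfer}, $\bar\D\le188\,\dT(\mu)$ and $S\le\dL(\mu')\le\frac52\dT(\mu)$. Finally, Lemma \ref{lem:twosided} gives $\CC(p)\le\frac12\dT(\mu)+\bar\D+3S\le200\,\dT(\mu)$.
\end{proof}

\section{Two applications}\label{sec:applications}

We begin with the question of Eldan, Lehec and Shenfeld. The bound on the Fisher information needs a separate argument, as we cannot appeal to joint convexity there.

\begin{proof}[Proof of Corollary \ref{cor:els}]
Take the decomposition of Lemma \ref{lem:discrete}. The Shannon entropy of $p$ is at most $S\le\dL(\mu)$. By joint convexity and \eqref{eq:basic},
$$\W^2(\mu,p*\gamma)\le\sum_kp_k\W^2(\mu_k,\gamma_{m_k})\le\bar\I,\qquad\D(\mu\|p*\gamma)\le\bar\D\le\tfrac12\bar\I,$$
and $\bar\I\le50\,\dL(\mu)$.

Let $w$ put weight $w_k=p_k^2/\sum_lp_l^2$ at $m_k$. Its entropy is at most $-\sum_kw_k\ln p_k$, and this is at most $S$ because $p_K$ and $-\ln p_K$ are negatively correlated. We have
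$$\nabla\ln\frac{d(w*\gamma)}{d\gamma}(x)=\sum_lr_l(x)m_l,\qquad r_l(x)=\frac{p_l^2\varphi(x-m_l)}{\sum_jp_j^2\varphi(x-m_j)}.$$
Since $r_l\le\sqrt{r_l}\le\frac{p_l}{p_k}\sqrt{\varphi(\cdot-m_l)/\varphi(\cdot-m_k)}$ for every $k$,
$$\int r_l\,d\gamma_{m_k}\le\frac{p_l}{p_k}\,e^{-\norm{m_k-m_l}^2/8}.$$
Let $L$ have conditional law $(r_l(X))_l$ given $(K,X)$, and let $Q$ be the law that $(K,X,L)$ would have if each $\mu_k$ were replaced by $\gamma_{m_k}$. The relative entropy of $(K,X,L)$ with respect to $Q$ is $\bar\D$, and the last display gives
$$\EE_Q\left[p_K\,e^{\norm{m_K-m_L}^2/8}\right]\le\sum_{k,l}p_kp_l=1.$$
By the Gibbs variational principle, $\EE\norm{m_K-m_L}^2\le8S+8\bar\D\le8S+4\bar\I$. With $v$ as in Lemma \ref{lem:discrete}, we conclude that
\begin{align*}
\I(\mu\|w*\gamma)&=\EE\norm{v(X)-\EE[m_L|X]}^2\le2\EE\norm{v(X)-m_K}^2+2\EE\norm{m_K-m_L}^2\\
&\le12\bar\I+20S\le600\,\dL(\mu).\qedhere
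\end{align*}
\end{proof}

For the second application we use van Handel's form \cite{vH} of Talagrand's sub-Gaussian comparison theorem. It provides a universal constant $c_0$ such that any random vector $Y$ with a $\sigma$-sub-Gaussian law can be coupled with $G\sim\gamma$ so that $Y=c_0\sigma\,\EE[G|Y]$.

\begin{proof}[Proof of Corollary \ref{cor:subg}]
Assume that $\dT(\mu)<\infty$, and take the decomposition of Theorem \ref{thm:discrete}(ii). By Jensen's inequality, the law $p$ of $m_K=\EE[X|K]$ is $\sigma$-sub-Gaussian. In the coupling above,
$$\EE\norm{m_K}^2=c_0\sigma\,\EE\langle m_K,G\rangle\le c_0\sigma\,\CC(p).$$
Now \eqref{eq:Dbounds} gives
$$\D(\mu\|\gamma)\le\bar\D+\frac{c_0\sigma}2\,\CC(p)\le(200+100c_0\sigma)\,\dT(\mu).\qedhere$$
\end{proof}

\end{document}
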